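# Uniform dimension bounds for 3-manifold groups and Luo's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedl, Gill and Tillmann found a closed graph manifold whose group is not detected by 2×2 matrices over finite commutative rings. We extend this to 5×5 matrices. We then show that it cannot be extended to all sizes: every orientable graph manifold group embeds in GL₂₄₅₀(ℂ). Finally, every compact 3-manifold group has a finite-index subgroup that embeds in GL₁₂(ℂ).

## 1. Introduction

Manifolds are connected, rings are commutative with 1, and PGLₙ(R) = GLₙ(R)/R^×. A group is *residually PGLₙ-finite* if each nontrivial element survives in a homomorphism to PGLₙ(R) for some finite ring R. A *graph manifold* is a compact orientable 3-manifold that can be cut along tori into Seifert fibred pieces.

### Previous results

Luo conjectured that all compact 3-manifold groups are residually PGL₂-finite.

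- Friedl, Gill and Tillmann [FGT] gave a closed graph manifold violating the conjecture and its SL₂, GL₂ and PSL₂ versions. Their proof is computer-assisted, and Gill [G1] repaired its projective cases. Gill [G2] also studied geometric manifolds.
- Button [Bu] found closed graph manifold groups that do not embed in GL₄ over any field.
- Wise [Wi] and Wu–Ye [WY] completed the proof that all compact 3-manifold groups are linear. They embed a finite-index subgroup of each closed non-geometric graph manifold group in dimension 5 and 73, respectively. The index is not controlled.
- For *mixed* manifolds, those with a JSJ torus and a hyperbolic piece, linearity comes from virtual specialness [PW]. This gives no uniform dimension, even for finite-index subgroups.

Whether a uniform dimension exists is asked in [FGT, Question 1.5] and [K3, Problem 3.37(b)]. Wu and Ye note that their construction does not give one.

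### New results

For i = 1, 2 let Gᵢ = ⟨aᵢ, bᵢ | aᵢ² = bᵢ³⟩ be a trefoil group, with fibre hᵢ = aᵢ² and meridian mᵢ = bᵢ⁻¹aᵢ. Let M₀ be the closed graph manifold obtained by gluing the two trefoil exteriors by

$$m_1=h_2,\qquad m_2=h_1^{-1}.$$

It belongs to a family studied by Motegi [Mo].

**Theorem 1.** Some nontrivial element of π₁M₀ is killed by every homomorphism to GLₙ(R) or PGLₙ(R), for every n ≤ 5 and every commutative ring R.

This also covers the subgroups SLₙ(R) and PSLₙ(R). It strengthens [FGT] and [Bu], and shows that Wise's dimension 5 requires passing to a cover. In §6 we also give a prime counterexample to Luo's conjecture that is not a graph manifold, answering [FGT, Question 1.4].

Call an embedding in GLₙ(ℂ) *scalar-free* if it remains injective in PGLₙ(ℂ). Our main result is the following.

**Theorem 2.** The fundamental group of every graph manifold has a scalar-free embedding in GL₂₄₅₀(ℂ).

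By induction of representations, dimension 4900 suffices for non-orientable manifolds double covered by graph manifolds.

**Theorem 3.** The fundamental group of every compact 3-manifold has a finite-index subgroup with a scalar-free embedding in GL₁₂(ℂ).

A finitely generated subring of ℂ is residually a finite field. So Luo's conjecture becomes true for graph manifolds with PGL₂₄₅₀, and virtually true for all compact 3-manifolds with PGL₁₂. In particular:

**Corollary.** There is a least n such that all graph manifold groups are residually PGLₙ-finite, and 6 ≤ n ≤ 2450.

We do not determine this n. We also do not decide whether mixed manifolds admit a uniform bound without passing to a cover. That is the remaining case of Problem 3.37(b).

### Methods and conventions

Faithfulness comes from Shalen's leading-coefficient method [Sh], in the rank-one form used in [DT, Wi, WY]. As in [Wi], we match boundary representations by making them symmetric in the two adjacent fibres. Wise uses a handle of the base surface to absorb the Euler number of a piece, which is why he needs a cover.

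The new ingredient for Theorem 2 is Proposition 3.2, which absorbs the Euler number without using a handle. The new ingredient for Theorem 3 is a way to match arbitrary cusp shapes in bounded dimension.

Modules are finite-dimensional over ℂ. For odd d, let V_d be the irreducible d-dimensional PSL₂(ℂ)-module. A parabolic element acts on it by one unipotent Jordan block.

Adding a trivial summand makes any embedding scalar-free. Induction from a subgroup of index k multiplies the dimension by k, and preserves faithfulness and scalar-freeness. We use geometrization and standard JSJ theory [AFW].

## 2. Gluing representations

Call a closed orientable irreducible 3-manifold *good* if it has a JSJ torus and each JSJ piece is either hyperbolic or Seifert fibred over an orientable hyperbolic orbifold. Fibres on the two sides of a torus are not parallel. Finite covers of good manifolds are good, with the lifted decomposition.

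**Lemma 2.1.** A closed orientable prime 3-manifold that is not hyperbolic, Seifert or Sol has a good cover of degree at most 2.

*Proof.* A Seifert piece either has hyperbolic base or is the twisted I-bundle over the Klein bottle. Fibre the latter over the Möbius band. The orientation characters of the bases vanish on the boundary tori. They therefore extend to a homomorphism to ℤ/2 that vanishes on the hyperbolic pieces.

In the associated cover all bases are orientable. The twisted I-bundles become copies of T²×I, which we collapse to tori. If the neighbour of such a bundle has fibre h, the fibres at the collapsed torus are h and ιh. Here ι is the reflection whose eigendirections are the two fibres of the bundle. By minimality of the JSJ decomposition, h is in neither eigendirection, so h and ιh are not parallel. ∎

Let G_v be the group of a piece of a good manifold. Let η_v: G_v → PSL₂(ℂ) be the hyperbolic holonomy or, for a Seifert piece, a finite-area uniformization of the base. A *standard module* for G_v is either

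- V₃ pulled back by η_v, or
- a lift of η_v to SL₂(ℂ) in which all peripheral elements are unipotent.

**Proposition 2.2.** Let N be good. Suppose each piece has an n-dimensional representation with a standard module as a direct summand. Suppose that on each JSJ torus the restrictions from the two sides are isomorphic. Then G = π₁N has a scalar-free embedding in GLₙ(ℂ).

*Proof.* Up to conjugation on each piece, the representations assemble to a homomorphism ρ: G → GLₙ(ℂ). Consider the Bass–Serre tree. Each vertex v has a standard summand F_v and a G_v-invariant complement, chosen equivariantly.

Write F_v = Symᵏ(ℂ²) with k ∈ {1,2}. The stabilizer G_e of an edge e at v fixes a unique line ℂp ⊂ ℂ², and different edges at v give different lines. Let x_{e,v} = pᵏ. Let f_{e,v} be the functional yᵏ ↦ det(p,y)ᵏ, extended by zero on the complement of F_v. Both are G_e-invariant, so they can be scaled equivariantly. They satisfy

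$$x_{e,v}\in\sum_{g\in G_e}(\rho(g)-1)\mathbb C^n,\qquad f_{e,v}(x_{e',v})\ne0\quad(e\ne e').\tag{1}$$

All these data are defined over a countable subfield of ℂ. Choose numbers algebraically independent over it: one number t, and two numbers α_{e,v}, β_{e,v} for each G-orbit of pairs (e,v). For an edge e with endpoints v and w, put

$$x_e=\alpha_{e,v}x_{e,v}+\alpha_{e,w}x_{e,w},\qquad f_e=\beta_{e,v}f_{e,v}+\beta_{e,w}f_{e,w}.$$

By (1), f_e(x_e) = 0. Suppose e ≠ e′ meet at v. The four terms of f_e(x_{e′}) involve distinct monomials, because G acts without inversions. The coefficient of β_{e,v}α_{e′,v} is nonzero by (1). Hence f_e(x_{e′}) ≠ 0.

Orient the edges invariantly. Assign to e the matrix 1 + t x_e f_e, and to its reverse the inverse matrix 1 − t x_e f_e. Let B(v,w) be the product of these matrices along the geodesic from v to w. Then

$$B(u,v)B(v,w)=B(u,w),\qquad \rho(g)B(v,w)\rho(g)^{-1}=B(gv,gw).$$

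So, for a base vertex o, the formula ρ′(g) = B(o,go)ρ(g) defines a representation.

Suppose the geodesic from o to go is e₁,…,e_m with m ≥ 1. The coefficient of tᵐ in ρ′(g) is

$$\pm\Big(\prod_{i<m}f_{e_i}(x_{e_{i+1}})\Big)\,x_{e_1}f_{e_m}\rho(g).$$

It has rank one, so ρ′(g) is not scalar.

The normal subgroup of elements with scalar image therefore fixes o. By minimality of the action, it fixes the whole tree. An element fixing two edges at v lies in ker η_v, which is trivial or the fibre subgroup. These kernels intersect trivially for adjacent vertices. ∎

The following is classical; compare [Sh].

**Lemma 2.3.** If finitely many countable groups Hᵢ have scalar-free embeddings in GLₙ(ℂ), with n ≥ 2, then so does their free product.

*Proof.* Choose a vector x that is not an eigenvector of any nontrivial g in any Hᵢ. Then choose a functional f with f(x) = 0 and f(gx) ≠ 0 for all such g. Each choice only has to avoid countably many proper subspaces.

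Put B = xf and conjugate Hᵢ by 1 + i·tB, with t transcendental over the data. The image of a reduced word g₁⋯g_m is a polynomial in t. Its leading coefficient is a nonzero multiple of the rank-one matrix Bg₁B⋯g_mB. ∎

## 3. Absorbing the Euler number

Let Γ ⊂ PSL₂(ℝ) be a lattice with s ≥ 0 cusps:

$$\Gamma=\Big\langle a_i,b_i,q_j,c_k\ \Big|\ q_j^{p_j}=1,\ \prod_{i=1}^g[a_i,b_i]\prod_jq_j\prod_{k=1}^sc_k=1\Big\rangle .$$

For a Γ-module W put

$$D(W)=W^{2g}\oplus\bigoplus_j(q_j-1)W\oplus\bigoplus_k(c_k-1)W.$$

An element of D(W) lists the values on the generators of a crossed homomorphism u of the free group. Let ∂u ∈ W be the value of u on the long relator. Note that u(q_j^{p_j}) = 0 automatically. The next lemma is standard Fox calculus; compare [Go].

**Lemma 3.1.** The image of ∂ is Σ_γ(γ−1)W. If W has no nonzero invariant functional, then the restriction map

$$\operatorname{res}:H^1(\Gamma,W)\to\bigoplus_kH^1(\langle c_k\rangle,W)$$

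is onto.

*Proof.* The value ∂u is the sum, over the factors of the relator, of (prefix)·u(factor). Also

$$u([a,b])=(1-aba^{-1})u(a)+(a-[a,b])u(b).$$

So the image lies in Σ_γ(γ−1)W.

Conversely, let a functional f kill the image. Assume inductively that f is invariant under the generators in a prefix. If the next factor is q_j or c_k, then f is invariant under it. If it is [a,b], then f is invariant under aba⁻¹ and ab, hence under a and b. Thus f is Γ-invariant, which proves the first claim.

For the second, prescribe the values u(c_k) arbitrarily. Then add an element of D(W) to make the value on the relator zero. This does not change the restricted classes. ∎

Write J_b = ℂ[X]/(Xᵇ). Given Γ-modules W₁,…,W_K, put

$$E=\bigoplus_{b=1}^K W_b\otimes J_b .$$

Let ρ₀ be the action of Γ on the factors W_b. Let Z be the centralizer of X in GL(E).

**Proposition 3.2.** Assume:

1. End_Γ(W_b) = ℂ for all b, and Hom_Γ(W_b,W_{b′}) = 0 for b ≠ b′.
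2. Whenever b is even and |b−b′| = 1, the map res on H¹(Γ, Hom(W_b,W_{b′})) has nonzero kernel.

Then for every e ∈ ℂ there are Aᵢ, Bᵢ, Q_j, C_k ∈ Z such that Q_j^{p_j} = 1, each C_k is conjugate in Z to ρ₀(c_k), and

$$\prod[A_i,B_i]\prod Q_j\prod C_k=\exp(eX).\tag{2}$$

*Proof.* **A grading.** Give Xⁱ ∈ J_b the weight 2i+1−b. The space Hom_{ℂ[X]}(J_b,J_{b′}) has a basis of maps 1 ↦ Xⁱ with max(0,b′−b) ≤ i < b′. Such a map has degree 2i+b−b′ ≥ |b−b′|.

So the Lie algebra 𝔷 = End_{ℂ[X]}(E) of Z is graded in degrees d ≥ 0. We have 𝔷₀ = ⊕End(W_b) and X ∈ 𝔷₂. For |b−b′| = 1, let j_{b′b}: J_b → J_{b′} be the basis map of degree one. In either order, j_{bb′}j_{b′b} = X.

**A solution for e = 0.** For each pair in assumption 2, choose a cocycle u_{b′b} representing a nonzero class in ker(res). Put

$$u(\gamma)=\sum u_{b'b}(\gamma)\otimes j_{b'b}\in\mathfrak z_1,\qquad \rho_1(\gamma)=(1+u(\gamma))\rho_0(\gamma).$$

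The operators u(γ) map the summands with b even to those with b odd, and kill the latter. Products of such operators vanish, so ρ₁: Γ → Z is a homomorphism. Since u is a coboundary on ⟨c_k⟩, the element ρ₁(c_k) is conjugate in Z to ρ₀(c_k).

Let τ_b(z) denote the trace of the End(W_b)-component of the degree-zero part of z ∈ 𝔷.

**Claim.** Every Ad ρ₁-invariant functional f on 𝔷 is a linear combination of the τ_b.

Let d be the largest degree on which f is nonzero. Write γz for Ad ρ₀(γ)z. The restriction of f to 𝔷_d is invariant for this action. By assumption 1, it vanishes on the off-diagonal blocks and is a multiple of the trace on each diagonal block. Hence d = 2m, and

$$f(\psi\otimes X^m)=t_b\operatorname{tr}\psi\qquad(\psi\in\operatorname{End}W_b),$$

where t_b = 0 for b ≤ m. If m = 0 the claim follows. Suppose m ≥ 1, so that t₁ = 0.

For z ∈ 𝔷_{d−1}, invariance of f applied to γ⁻¹z gives

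$$f([u(\gamma),z])=f(\gamma^{-1}z)-f(z).\tag{3}$$

Fix b even and b′ adjacent to it. Take z = φ⊗X^{m−1}j_{bb′} with φ ∈ Hom(W_{b′},W_b). There is w ∈ Hom(W_b,W_{b′}) such that f(z) = tr(wφ) for all φ. Then (3) reads

$$(t_{b'}-t_b)\operatorname{tr}\big(u_{b'b}(\gamma)\varphi\big)=\operatorname{tr}\big((\gamma w-w)\varphi\big).$$

So (t_{b′}−t_b)u_{b′b} is a coboundary, which forces t_{b′} = t_b. All the t_b therefore equal t₁ = 0. This contradicts the choice of d and proves the claim.

**Deforming the solution.** Let Φ be the map given by the left side of (2). Let Aᵢ and Bᵢ range over Z, and let Q_j and C_k range over the Z-conjugacy classes of ρ₁(q_j) and ρ₁(c_k).

The determinants of the degree-zero blocks are characters of Z, and Φ(ρ₁) = 1. So Φ takes values in their common kernel Z′. The Lie algebra of Z′ is ⋂ker τ_b.

After right translation, the derivative of Φ at ρ₁ is the map ∂ for the module (𝔷, Ad ρ₁). By Lemma 3.1 and the claim, its image is ⋂ker τ_b. Thus Φ is a submersion to Z′ at ρ₁, and its image contains exp(εX) for some ε ≠ 0.

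Finally, for r ∈ ℂ^× consider the operator that multiplies vectors of weight w by rʷ. It commutes with ρ₀(Γ), normalizes Z, and conjugates X to r²X. It therefore turns a solution for ε into a solution for r²ε. This gives every e ≠ 0. ∎

Now let

$$\tilde\Gamma=\Big\langle a_i,b_i,q_j,c_k,h\ \Big|\ h\text{ central},\ q_j^{p_j}=h^{r_j},\ \prod[a_i,b_i]\prod q_j\prod c_k=h^{r}\Big\rangle$$

be the group of an orientable Seifert manifold with base group Γ. Given any α_k ∈ ℚ, solve (2) with e = r − Σr_j/p_j − Σα_k. We obtain a representation of this group on E:

$$a_i\mapsto A_i,\quad b_i\mapsto B_i,\quad h\mapsto\exp X,\quad q_j\mapsto Q_j\exp\!\Big(\frac{r_j}{p_j}X\Big),\quad c_k\mapsto C_k\exp(\alpha_kX).\tag{4}$$

## 4. Proof of Theorem 2

### 4.1. The modules W_b

In this subsection s ≥ 1.

**Lemma 4.1.** Γ has infinitely many non-isomorphic irreducible 7-dimensional modules on which every c_k acts by one unipotent Jordan block.

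*Proof.* Consider the variety of homomorphisms Γ → SL₇(ℂ) sending each q_j and c_k into the conjugacy class it has on V₇. The class of c_k has dimension 42. The eigenvalues of q_j are ζ⁻³,…,ζ³, with ζ a primitive p_j-th root of unity. So its class has dimension d_j = 24 if p_j = 2, and d_j ≥ 32 otherwise.

Every component of the variety has dimension at least

$$96g+42s+\sum d_j-48 .$$

This is at least 50. That is clear if g ≥ 1 or s ≥ 3. If (g,s) = (0,2), there is at least one cone point. If (g,s) = (0,1), there are at least three cone points, or two that are not both of order 2.

The module V₇ is irreducible, since Γ is Zariski dense. Irreducibility is an open condition, and conjugation orbits have dimension at most 48. The lemma follows. ∎

For 1 ≤ b ≤ 13 define partitions

$$\lambda_1=\lambda_{13}=(11,3),\qquad\lambda_3=\lambda_{11}=(13,1),\qquad\lambda_7=(7).$$

For the other b, let λ_b have parts b and 14−b. The set

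$$\Lambda=\{(b,a): a\text{ is a part of }\lambda_b\}$$

is symmetric under (b,a) ↦ (a,b). So the module

$$\mathcal E=\bigoplus_{(b,a)\in\Lambda}\mathbb C[X,Y]/(X^b,Y^a)$$

is unchanged, up to isomorphism, by exchanging X and Y. Its dimension is 14·91 − 49 = 1225.

Choose 23 pairwise non-isomorphic modules from Lemma 4.1. Name them U₇, and U_b, U′_b for b ∈ {2,…,13}∖{7}. Put W₁ = V₁₁ and W₇ = U₇. For each remaining b, choose an extension

$$0\to U'_b\to W_b\to U_b\to0$$

on which every c_k has Jordan type λ_b.

Such an extension exists. For 1 ≤ a ≤ 6, the element (X^{7−a},1) of J_{14−a}⊕J_a generates a copy of J₇ with quotient J₇. So the required extension exists over each ⟨c_k⟩. By Lemma 3.1 applied to Hom(U_b,U′_b), one extension over Γ realizes all of these.

We check the assumptions of Proposition 3.2.

The extensions do not split, since λ_b ≠ (7,7). Their two factors are non-isomorphic, so their endomorphisms are scalars. Different W_b have no common composition factor. This proves assumption 1.

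Let b ≠ b′, and let U, U′ be composition factors of W_b, W_{b′}. For unipotent blocks of sizes a and a′, the first cohomology of ℤ with coefficients in their Hom-space has dimension min(a,a′). Lemma 3.1 therefore gives

$$\dim H^1(\Gamma,\operatorname{Hom}(U,U'))\ge7s.$$

Also H⁰(Γ,Hom(U,U′)) = 0, and H² vanishes because Γ is virtually free. So dim H¹(Γ,Hom(W_b,W_{b′})) is the sum of these dimensions over all pairs of factors. For adjacent b and b′ we obtain:

| {b,b′} | dimension of the source of res | dimension of the target |
|---|---|---|
| {1,2} | ≥ 14s | (2+11)s = 13s |
| {6,7}, {7,8} | ≥ 14s | (6+7)s = 13s |
| all others | ≥ 28s | (14+2a)s ≤ 26s |

In the last row, a ≤ 6 is the smallest part occurring in λ_b or λ_{b′}. This proves assumption 2.

### 4.2. Good graph manifolds

Consider a piece with fibre h and boundary groups T_k = ⟨h,c_k⟩. Let h′_k be the fibre on the other side of T_k. In T_k⊗ℚ write

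$$c_k=\alpha_kh+\beta_kh'_k,\qquad\beta_k\ne0.$$

Take the representation (4) for these α_k and the modules of §4.1. Add the standard module V₃, which supplies the part 3 of λ₁.

The group T_k acts unipotently, so its action is determined by the logarithms of h and h′_k. On E these are X and β_k⁻¹ log C_k. This pair is simultaneously conjugate to (X, β_k⁻¹ log ρ₀(c_k)). On V₃ they are zero and a nilpotent block of size 3.

So the restriction to T_k is 𝓔, with h acting as exp X and h′_k as exp Y. From the other side we get the same description with X and Y exchanged. The two restrictions are isomorphic. Proposition 2.2 now gives a scalar-free embedding in GL₁₂₂₅(ℂ).

### 4.3. Closed Seifert and Sol manifolds

Suppose the base orbifold is hyperbolic. After passing to a cover of degree at most 2, it is orientable, with s = 0. By Lemma 3.1,

$$\dim H^1(\Gamma,V_{23})=46(g-1)+\sum_j\big(22-2\lfloor11/p_j\rfloor\big).$$

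A summand equals 12 for p_j = 2 and 16 for p_j = 3. It is at least 18 for p_j ≥ 4, and at least 20 for p_j ≥ 6.

The dimension is positive if g ≥ 1, since genus one requires a cone point. If g = 0, the sum is at least 48 in each possible case:

- four or more cone points;
- three cone points, all of order at least 3;
- orders (2,p,q) with p,q ≥ 4;
- orders (2,3,q) with q ≥ 7.

So Proposition 3.2 applies with W₁ = V₂₃ and W₂ = ℂ. The sum of (4) and V₃ is faithful, because V₃ has kernel ⟨h⟩ and exp X has infinite order. It has dimension 28, so the original group embeds in dimension 56.

If the base is Euclidean, a subgroup of index at most 12 is ℤ³ or a Heisenberg lattice, and embeds in GL₃(ℂ). The remaining Seifert groups are ℤ, ℤ/2 ∗ ℤ/2, and finite subgroups of SO(4). A Sol group has a subgroup ℤ²⋊ℤ ⊂ GL₃(ℤ) of index at most 2.

### 4.4. Conclusion

A graph manifold with boundary is a retract of its double, which is a closed graph manifold. The prime summands of a closed graph manifold have no hyperbolic pieces. By Lemma 2.1 and §§4.2–4.3, the group of each summand has a scalar-free embedding in dimension 2·1225 = 2450. Lemma 2.3 finishes the proof. ∎

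## 5. Proof of Theorem 3

In this section homology has complex coefficients. For a compact oriented 3-manifold P, the kernel of H₁(∂P) → H₁(P) is a Lagrangian subspace defined over ℚ.

### 5.1. Product pieces of large genus

**Lemma 5.1.** There is a constant g₀ with the following property. Let Σ be a compact orientable surface with boundary, of genus at least g₀, and let r ∈ {1,3}. Suppose each boundary torus of Σ×S¹ has a unipotent representation of dimension 2r+1. Suppose that in each of them the fibre acts as 1+X, with X² = 0 and rank X = r. Then these representations are, up to isomorphism, the restrictions of one representation of π₁(Σ×S¹).

*Proof.* Conjugate so that X is the same for all the tori. Its centralizer Z is connected. In the grading of §3,

$$\mathfrak z=\mathfrak z_0\oplus\mathfrak z_1\oplus\mathfrak z_2,\qquad\mathfrak z_0=\mathfrak{gl}_1\oplus\mathfrak{gl}_r,\qquad[\mathfrak z_0,\mathfrak z_1]=\mathfrak z_1,\qquad[\mathfrak z_1,\mathfrak z_1]=\mathfrak z_2 .$$

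So [Z,Z] contains SL_r and the unipotent radical, and hence every unipotent element of Z.

In a connected algebraic group, every element of the commutator subgroup is a product of boundedly many commutators [Bo, §2]. For large genus we can therefore solve the surface relation in Z. ∎

### 5.2. Choosing a cover

We use three published results.

- For a closed orientable irreducible N, given finite-index subgroups H_v of the JSJ vertex groups, some finite-index normal subgroup of π₁N meets each G_v inside H_v [WZ, Theorem A].
- Mixed 3-manifold groups virtually embed in right-angled Artin groups [PW]. In such a group, each finitely generated abelian subgroup is a retract of a finite-index subgroup [Mi].
- Abelian subgroups of Haken 3-manifold groups are separable [Ha].

Call two distinct boundary tori of a piece *twins* if they have the same image in its first homology.

**Lemma 5.2.** Every good manifold has a finite cover N with the following properties.

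(a) If N has a hyperbolic piece, then H₁(T) → H₁(N) is injective for every JSJ torus T.

(b) Every Seifert piece is a product Σ×S¹ with genus at least g₀.

(c) Every piece has a 2-dimensional standard module.

(d) No hyperbolic piece has twins.

*Proof.* For (a), take a finite-index normal subgroup contained in subgroups that retract onto the JSJ torus groups. Property (a) persists in finite covers. By [WZ], it now suffices to achieve each other property in a finite cover of one piece, in a way that persists in further covers.

This is standard for (b). For (c), lift η_v to SL₂(ℂ). This is possible for product pieces because their base groups are free, and for hyperbolic pieces by [Cu]. Then pass to a congruence subgroup modulo a maximal ideal of odd residue characteristic. It contains no element of trace −2.

For (d), let T and T′ be twins in a hyperbolic piece P. By the Lagrangian property, the resulting isomorphism H₁(T) → H₁(T′) reverses the intersection forms. Three tori cannot be related pairwise in this way, so a torus has at most one twin.

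Twins in a finite cover of P project to twins. Indeed, if they covered the same torus, the isomorphism between their homology groups would preserve orientation. It is therefore enough to find, for each pair T, T′, a finite cover with no twins above that pair.

Dehn fill T alone so that the result is hyperbolic. In the filled group, π₁T has cyclic image and π₁T′ injects. Separability of 2π₁T′ gives a finite quotient of π₁P in which π₁T has cyclic image and π₁T′ has non-cyclic image. In the associated regular cover, twins have equal stabilizers in the deck group, by uniqueness of twins. So no lift of T is a twin of a lift of T′. ∎

Fix such an N. We construct two families of representations of its pieces, of dimensions 7 and 5. Each family will match across all the tori.

### 5.3. A five-dimensional abelian representation

For a torus T and a subspace ν ⊂ H₁(T), let L_ν be the π₁T-module ℂ ⊕ H₁(T)/ν with action

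$$t(y,z)=(y,\ z+y[t]).$$

Thus L₀ has dimension 3, and L_ν has dimension 2 when ν is a line. We also index by a vector spanning the line.

Let P be a compact oriented manifold whose boundary consists of tori T_j, with each H₁(T_j) injecting in H = H₁(P). Choose bases σ_j, μ_j of H₁(T_j) and nonzero vectors k_j ∈ ℂ². Put

$$\mathcal R=\operatorname{span}\{\sigma_j\otimes k_j\}\subset H\otimes\mathbb C^2 .$$

The image of each H₁(T_j)⊗ℂ² in (H⊗ℂ²)/𝓡 has dimension at most 3. A generic linear map π: (H⊗ℂ²)/𝓡 → ℂ³ is injective on all these images. Let π₁P act on ℂ²⊕ℂ³ by

$$g(y,z)=\big(y,\ z+\pi([g]\otimes y)\big).\tag{5}$$

### 5.4. The seven-dimensional family

Give each boundary torus of each piece its boundary orientation, and the Hermitian form √−1·(x·ȳ) on its first homology.

On a cusp of a hyperbolic piece, the standard module restricts to L_τ for a non-real line τ. Choose all holonomies compatibly with the orientation of N. Then the form has the same sign on all these lines, say positive. At each boundary torus of a Seifert piece, choose any positive line.

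Each JSJ torus now has two lines τ and σ, one from each side. We realize on it, from both sides, the module

$$L_\tau\oplus L_\sigma\oplus L_0 .\tag{6}$$

A fibre is a real class, so it acts on (6) as 1+X with X² = 0 and rank X = 3. Lemma 5.1 therefore handles the Seifert pieces.

Let P be a hyperbolic piece, and let σ_j span the line coming from the other side of T_j. The span of the σ_j in H₁(∂P) is negative definite and half-dimensional. The Hermitian form vanishes on the Lagrangian kernel. So the σ_j map to a basis of the image of H₁(∂P) in H.

Write μᵢ = Σ_j ℓ_{ij}σ_j in H. At least two of the ℓ_{ij} with j ≠ i are nonzero. If none were, H₁(Tᵢ) would not inject. If exactly one were, the image of H₁(Tᵢ) would contain some σ_j and its complex conjugate, making Tᵢ and T_j twins.

Choose the k_j pairwise non-proportional. Suppose μᵢ⊗y + σᵢ⊗y′ ∈ 𝓡. Then y is a multiple of two different k_j. So y = 0, and then y′ ∈ ℂkᵢ. Hence π induces an isomorphism

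$$(H_1(T_i)\otimes\mathbb C^2)/\mathbb C(\sigma_i\otimes k_i)\ \cong\ \mathbb C^3 .$$

Splitting ℂ² as ℂkᵢ plus a complement shows that (5) restricts to L_{σᵢ}⊕L₀ on Tᵢ. Adding the standard module of P gives (6).

### 5.5. The five-dimensional family

Glue the hyperbolic pieces along all tori that have hyperbolic pieces on both sides. Let P be a component of the result. On each boundary torus T_j of P, let σ_j be the fibre of the adjacent Seifert piece.

Let S ⊂ H be the span of the σ_j, and put I = {i : μᵢ ∉ S}. If i ∉ I, the Lagrangian kernel contains an element μᵢ − Σℓ_{ij}σ_j. Pairing it with any relation Σc_jσ_j = 0 gives cᵢ = 0. Therefore

$$S=S_I\oplus\bigoplus_{j\notin I}\mathbb C\sigma_j,\qquad S_I=\operatorname{span}\{\sigma_j:j\in I\}.\tag{7}$$

Take k_j equal to one vector k for all j ∈ I. Take k and the remaining k_j pairwise non-proportional. Then

$$\mathcal R=(S_I\otimes k)\oplus\bigoplus_{j\notin I}\mathbb C(\sigma_j\otimes k_j).$$

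For every i we have

$$\mathcal R\cap(\sigma_i\otimes\mathbb C^2)=\mathbb C(\sigma_i\otimes k_i),\qquad \mu_i\otimes k_i\notin\mathcal R+\sigma_i\otimes\mathbb C^2 .\tag{8}$$

The first statement is immediate. If the second failed, then μᵢ ∈ S, so i ∉ I. Comparing components in (7) would then give μᵢ ∈ ℂσᵢ, contradicting (a).

By (8), the map y ↦ π(σᵢ⊗y) has rank one. Also there is a functional f on ℂ³ that kills its image and satisfies fπ(μᵢ⊗kᵢ) = 1. The vectors kᵢ and π(μᵢ⊗kᵢ) span a π₁Tᵢ-submodule of (5) isomorphic to L_{σᵢ}. It has the invariant complement

$$\{y:f\pi(\mu_i\otimes y)=0\}\oplus\ker f .$$

This complement has dimension 3, and the fibre σᵢ acts on it as 1+X with X² = 0 and rank X = 1.

Use the restrictions of (5) on the hyperbolic pieces of P. On a torus between Seifert pieces with fibres h and h′, prescribe L_h⊕L_{h′}⊕ℂ.

Each boundary torus of a Seifert piece with fibre h now carries L_h plus a 3-dimensional module as in Lemma 5.1. The standard module realizes the summands L_h, and Lemma 5.1 realizes the complements.

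### 5.6. Conclusion

In the sum of the two families, every piece has a standard summand. Proposition 2.2 gives a scalar-free embedding of π₁N in GL₁₂(ℂ).

Closed geometric 3-manifold groups virtually embed in GL₆(ℂ). The only case needing comment is a circle bundle over a closed orientable surface of genus at least 2. Its group embeds in PSL₂(ℝ) × Heis(ℝ): in the Heisenberg factor, send the fibre to a nontrivial central element and use one handle to satisfy the relation.

For an arbitrary compact 3-manifold, double along the boundary and pass to the orientation cover. This reduces the theorem to a free product G₁∗⋯∗G_r of groups of closed orientable prime manifolds. By Lemma 2.1 and the above, each Gᵢ has a finite-index normal subgroup Hᵢ with a scalar-free embedding in GL₁₂(ℂ).

The kernel of the map to ∏Gᵢ/Hᵢ is a free product of finitely many copies of the Hᵢ and of ℤ. Lemma 2.3 applies. ∎

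## 6. Proof of Theorem 1

### 6.1. From rings to fields

**Lemma 6.1.** Let G = G₁ ∗_T G₂ be finitely presented. Assume that T has infinite index in both factors and contains no nontrivial normal subgroup of G.

(i) No two nontrivial normal subgroups of G commute.

(ii) If G embeds in PGLₙ(K) for no field K, then some nontrivial normal subgroup is killed by all homomorphisms G → PGLₙ(R), for all rings R.

*Proof.* (i) G acts faithfully on its Bass–Serre tree, with no invariant end, line or proper subtree. A group of elliptic elements fixes a vertex or a unique end. So every nontrivial normal subgroup contains a hyperbolic element.

Let g and g′ be hyperbolic elements of two commuting normal subgroups. Every conjugate of g commutes with g′, so it has the same axis as g′. That axis is then G-invariant, a contradiction.

(ii) We use the universal representation of [FGT]. Let A be the ring generated over ℤ by the entries and inverse determinants of one generic matrix for each generator, modulo the conditions that the relators be scalar. Every homomorphism G → PGLₙ(R) factors through φ: G → PGLₙ(A). Suppose φ is injective.

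The ring A is Noetherian. So it has finitely many minimal primes 𝔭, and its nilradical 𝔫 is nilpotent. Let N_𝔭 be the kernel of G → PGLₙ(Frac(A/𝔭)). Then φ(⋂N_𝔭) lies in the image of the nilpotent group 1+Mₙ(𝔫).

By (i), G has no nontrivial nilpotent normal subgroup, so ⋂N_𝔭 = 1. Also by (i), a finite intersection of nontrivial normal subgroups is nontrivial. So some N_𝔭 is trivial, contrary to the hypothesis. ∎

**A prime counterexample that is not a graph manifold.** Glue a trefoil exterior to a figure-eight knot exterior by any homeomorphism. The result is closed and irreducible, has a hyperbolic piece, and its group satisfies the assumptions of Lemma 6.1. In PGL₂(K), the centralizer of an element of infinite order is abelian. The trefoil fibre has non-abelian centralizer. So this manifold violates Luo's conjecture.

Now let G = π₁M₀ and T = ⟨h₁,h₂⟩. The normal core of T in Gᵢ is ⟨hᵢ⟩, so Lemma 6.1 applies. The longitudes

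$$l_1=h_1h_2^{-6}\in[G_1,G_1],\qquad l_2=h_2h_1^{6}\in[G_2,G_2]$$

are independent in T. Mayer–Vietoris gives H₂(G;ℤ) = 0. Hence projective representations of G over algebraically closed fields lift to linear ones.

It suffices to show that G embeds in GL₅(K) for no algebraically closed field K. Indeed, Lemma 6.1 then gives an element γ ≠ 1 killed in every PGLₙ(R) with n ≤ 5. Since G has trivial centre, some commutator [γ,g] is nontrivial. It is killed in every GLₙ(R) as well.

### 6.2. There is no faithful five-dimensional representation

Suppose G acts faithfully on E = K⁵.

**Step 1: the eigenvalues of T are roots of unity.** This argument is in the spirit of [Do]. Let (x_j,y_j) be the joint eigenvalues of (h₁,h₂), with multiplicity. Let ν: K^× → ℚ be any homomorphism. Each generalized eigenspace of hᵢ is Gᵢ-invariant, so lᵢ has determinant 1 on it. Hence

$$\sum\nu(x_j)\big(\nu(x_j)-6\nu(y_j)\big)=0=\sum\nu(y_j)\big(\nu(y_j)+6\nu(x_j)\big).$$

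Adding gives Σ(ν(x_j)² + ν(y_j)²) = 0. So all the x_j and y_j are roots of unity.

Since h₁ has infinite order, K has characteristic zero, and we may take K = ℂ. Let X and Y be the logarithms of the unipotent parts of h₁ and h₂. Both are nonzero. The operator X commutes with G₁, and Y commutes with G₂.

**Step 2: three observations.** We state them for G₁. They also hold for G₂, with (X,Y) replaced by (Y,−X).

(A) *Y is nonzero on some composition factor of the G₁-module E.*

Otherwise a nontrivial power of m₁ acts trivially on all the factors, so its normal closure in G₁ is nilpotent. But G₁/⟨h₁⟩ = PSL₂(ℤ) has no nontrivial nilpotent normal subgroup.

(B) *On a G₁-subquotient that is free over ℂ[X]/(X²), the trace of X−6Y over this ring is zero.*

The element l₁ has determinant 1 over this ring, and some power l₁ᵏ with k > 0 equals exp k(X−6Y).

(C) *On an irreducible 2-dimensional G₁-module where m₁ has a single eigenvalue, l₁ has the single eigenvalue −1.*

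Twist by a character to make m₁ unipotent. This does not change l₁, and the image now lies in SL₂(ℂ). So h₁ = ±1. If h₁ = 1, then a₁ = ±1 and the image is abelian. Hence h₁ = −1, which proves (C).

**Step 3: X and Y have rank one.** Each G₁-composition factor is a subquotient of the multiplicity space of the Jordan blocks of X of some fixed size. By (A), Y is nonzero on one such space, which must have dimension at least 2. So X has Jordan type (3,1,1), (2,2,1) or (2,1,1,1). The same holds for Y. In particular, rank Y ≤ 2.

Suppose X has type (3,1,1). By (B) applied to im X, we have XY = X²/6. So im Y contains im X² and a vector outside ker X. Since Y is nonzero on ker X/im X², its image also contains a vector of ker X outside im X². Thus rank Y ≥ 3, a contradiction. By symmetry, X² = Y² = 0.

Suppose X has type (2,2,1). By (A), the module im X is irreducible and XY ≠ 0. Choose v with XYv ≠ 0 in a generalized T-eigenspace E_α. Then v, Xv, Yv, XYv are independent, and α(l₁) = −1 by (C).

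The character γ of T on the line ker X/im X satisfies γ(l₁) = 1. So γ ≠ α, and E_α ≅ ℂ[X,Y]/(X²,Y²). For some i we have γ(hᵢ) ≠ α(hᵢ), so E_α is Gᵢ-invariant. This contradicts (B): over ℂ[X]/(X²) the traces of X and Y are 2X and 0, and symmetrically over ℂ[Y]/(Y²).

So X has rank one, and by symmetry so does Y. It follows that XY = 0.

**Step 4: the characters of T.** Put

$$M_1=\ker X/\operatorname{im}X,\qquad M_2=\ker Y/\operatorname{im}Y.$$

Each Mᵢ is a 3-dimensional Gᵢ-module. By (A), Y is nonzero on M₁ and X is nonzero on M₂. In particular there is a vector v ∈ ker Y∖ker X.

Let β and α be the characters of T on im X and im Y. They extend to G₁ and G₂ respectively, so

$$\beta(l_1)=\alpha(l_2)=1.$$

The characters of T on M₁ are α, α, γ for some γ. Those on E are then β, β, α, α, γ, and those on M₂ are β, β, γ. There are two possibilities for M₁.

- If M₁ is reducible, then (A) and (C) give α(l₁) = −1 and γ(l₁) = 1.
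- If M₁ is irreducible, then α(h₁) = γ(h₁) and α ≠ γ. Indeed, if α = γ, then m₁ is a scalar times a transvection. The group G₁ is generated by two conjugates of m₁, and these would have a common eigenvector.

The same holds for M₂, with α and β exchanged and the index 1 replaced by 2.

Next, *some composition factor U of M₁ has Ext¹_{G₁}(U, im X) ≠ 0.* Otherwise im X has a G₁-invariant complement in ker X. The quotient of E by this complement has basis v, Xv, and Y vanishes on it. This contradicts (B).

Since h₁ is central in G₁, it acts on U by β(h₁). Together with the symmetric statement, this gives

$$\beta(h_1)\in\{\alpha(h_1),\gamma(h_1)\},\qquad\alpha(h_2)\in\{\beta(h_2),\gamma(h_2)\}.\tag{9}$$

**Step 5: the contradiction.** Suppose M₁ is irreducible. By (9), the characters α, β, γ agree on h₁, and then α ∈ {β,γ}. So α = β ≠ γ, and β(h₂) ≠ γ(h₂). Thus M₂ is reducible, which gives β(l₂) = −1. This contradicts α(l₂) = 1.

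So M₁ is reducible, and by symmetry so is M₂. Therefore

$$(\alpha,\beta,\gamma)(l_1)=(-1,1,1),\qquad(\alpha,\beta,\gamma)(l_2)=(1,-1,1).$$

A character ψ of T with ψ(h₁) = 1 and ψ(l₂) = −1 satisfies ψ(h₂) = −1, and hence ψ(l₁) = 1. The character α/β sends both longitudes to −1, so α(h₁) ≠ β(h₁).

Thus U is the one-dimensional factor, with character γ. The character γ/β kills h₁ and sends l₂ to −1, so it sends m₁ = h₂ to −1. Hence

$$\operatorname{Ext}^1_{G_1}(U,\operatorname{im}X)=H^1(G_1,\mathrm{sgn}),$$

where sgn(a₁) = −1 and sgn(b₁) = 1.

A cocycle u with these coefficients satisfies 3u(b₁) = u(a₁²) = 0, so it is a coboundary. The Ext group therefore vanishes, contradicting the choice of U. ∎
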